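\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\boldsymbol{\varepsilon}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
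\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title[Prime tuples in number fields]{The Prime $k$-Tuples Conjecture in Number Fields with Many Units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k$ we show that there is a number field $K_k$ such that the qualitative prime $k$-tuples conjecture holds in every number field containing $K_k$. We also prove that the rational primes contain infinitely many $k$-term arithmetic progressions whose common difference has all its prime factors bounded in terms of $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with ring of integers $\OO$. An element of $\OO$ is \emph{prime} if it generates a non-zero prime ideal. Distinct elements $h_1,\dots,h_k$ of $\OO$ form an \emph{admissible} tuple if they miss a residue class modulo every prime ideal. The prime $k$-tuples conjecture for $K$ asserts that, for each admissible tuple, there are infinitely many $\alpha\in\OO$ for which
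\begin{equation}\label{1.1}
\alpha+h_1,\quad \alpha+h_2,\quad\dots,\quad \alpha+h_k
\end{equation}
are all prime. For $K=\Q$ this goes back to Dickson \cite{Di} and to Hardy and Littlewood \cite{HL}; for general $K$ see Gross and Smith \cite{GS}. As far as we know, when $k\ge3$ it has not been established in any number field, even for one prescribed tuple. We prove it in all fields containing a certain field that depends only on $k$.

\begin{theorem}\label{T1}
For every $k\ge2$ there is a number field $K_k$ with the following property. If $K\supseteq K_k$ is a number field and $h_1,\dots,h_k\in\OO$ are distinct, then the elements \eqref{1.1} are simultaneously prime for infinitely many $\alpha\in\OO$. More precisely, for all large $X$ there are $\gg X(\log X)^{-k}$ elements $\alpha\in\OO$ for which each $|\Nm(\alpha+h_i)|$ is a rational prime not exceeding $X$.
\end{theorem}

These fields have no prime ideals of small norm, so every $k$-tuple in them is admissible. Thus, for example, $\alpha+1,\alpha+2,\dots,\alpha+k$ are all prime infinitely often. The same proof gives a result on the ordinary primes.

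\begin{theorem}\label{T2}
For every $k\ge2$ there is an integer $z=z(k)$ with the following property. Let $h_1,\dots,h_k$ be distinct integers. For all large $X$ there is a positive integer $u$, with no prime factor greater than $z$, such that
\[ n+uh_1,\quad n+uh_2,\quad\dots,\quad n+uh_k \]
are all primes not exceeding $X$ for $\gg X(\log X)^{-k}$ integers $n$.
\end{theorem}

Taking $h_i=i$, we find infinitely many $k$-term progressions of primes whose common differences are composed of primes from one finite set. Dividing by $u$, we see that the prime $k$-tuples conjecture holds in the ring $\Z[1/z!]$.

Earlier work approaches \eqref{1.1} from two sides. The method of Maynard \cite{Ma} and Tao, extended to number fields by Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{CHLPT}, gives $m$ primes among the elements \eqref{1.1} when $k$ is large in terms of $m$ and $K$, without saying which they are. In $\mathbb F_q[t]$, Entin observed that rescaling by constants then produces prescribed differences \cite{CHLPT}. Such a rescaling can normalize two points, but not three. Other results in $\mathbb F_q[t]$, by methods special to positive characteristic, are due to Hall \cite{Ha}, Pollack \cite{Po}, and Sawin and Shusterman \cite{SS}.

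On the other side, Green and Tao \cite{GT1} make all of $n+uh_1,\dots,n+uh_k$ prime when the dilation $u$ is free, and Kai, Mimura, Munemasa, Seki and Yoshino \cite{KMMSY} do so in every number field. Over $\Z$, Tao and Ziegler showed that $u$ may be taken to be a perfect power \cite{TZ1}, or of size $(\log X)^{O(1)}$ \cite{TZ2}. For progressions the best exponent known is $k2^{k-3}+o(1)$, due to Shao \cite{Sh}. None of these theorems bounds the prime factors of $u$, and to reach \eqref{1.1} we need $u$ to be a unit.

Theorems \ref{T1} and \ref{T2} are cases of a single statement. Call a multiplicatively closed set $U\subseteq\OO\setminus\{0\}$ \emph{$D$-rich} if
\begin{enumerate}
\item[(a)] $U$ contains $D$ multiplicatively independent elements;
\item[(b)] there is $\theta\in\OO$ such that $U$ contains
\[ P_y(\theta)=y_1+y_2\theta+\dots+y_r\theta^{r-1} \]
whenever $r\le D$ and $y_1,\dots,y_r\in\{1,\dots,D\}$ have greatest common divisor $1$;
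\item[(c)] every prime ideal of norm at most $D$ divides an element of $U$.
\end{enumerate}
Let $\cP$ be the set of totally positive elements of $\OO$ whose norm is a rational prime, and put
\begin{equation}\label{1.2}
\Pi(X)=\sup_{u\in U}\#\{\alpha\in\OO:\ \alpha+uh_i\in\cP,\ \Nm(\alpha+uh_i)\le X\ \ (1\le i\le k)\}.
\end{equation}

\begin{theorem}\label{T3}
For every $k\ge2$ there is $D=D(k)$ such that, if $K$ is any number field, $U$ is $D$-rich, and $h_1,\dots,h_k\in\OO$ are distinct, then $\Pi(X)\gg X(\log X)^{-k}$ for all large $X$.
\end{theorem}

We will average over $u\in U$, which supplies a second variable. This variable takes only a power of $\log X$ values, and it ranges over a set with almost no additive structure. The relative Szemer\'edi theorems in \cite{GT1,CFZ,TZ2,Sh} rely on translating the common difference, and so do not apply. We replace them by the following theorem, in which no structure is required of the main factor of the difference.

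Let $\Gamma$ be a free abelian group of finite rank. For each $N$ let $G_N$ be a finite abelian group, and let $E_N$ be a finite non-empty family of homomorphisms $\eps:\Gamma\to G_N$. By a function on $G$ we mean a sequence of real functions on the groups $G_N$, and we usually omit $N$. For $v\in\Gamma^m$ and $\beps\in E^m$ write $\beps\cdot v=\eps_1v_1+\dots+\eps_mv_m$. A function $\nu\ge0$ on $G$ is \emph{$t$-pseudorandom} if
\begin{equation}\label{1.3}
\lim_{N\to\infty}\E_{x\in G}\,\E_{\beps\in E^m}\prod_{v\in V}\nu(x+\beps\cdot v)=1
\end{equation}
for every $m\ge1$ and every set $V\subset\Gamma^m$ with $|V|\le t$.

\begin{theorem}\label{T4}
Given $k\ge2$ and $B\ge1$, there is $r=r(k,B)$ with the following property. Let $\varphi_1,\dots,\varphi_k:\Z^r\to\Gamma$ be distinct homomorphisms. Let $f\ge0$ be a function on $G$ with $\E f\to1$, and suppose that for every $t\ge1$ there is a $t$-pseudorandom $\nu$ with $f\le Bt\nu$. Then there is a primitive vector $y\in\Z^r$ with positive coordinates such that $\varphi_1(y),\dots,\varphi_k(y)$ are distinct and
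\begin{equation}\label{1.4}
\limsup_{N\to\infty}\ \E_{x\in G}\,\E_{\eps\in E}\prod_{i=1}^kf\big(x+\eps\varphi_i(y)\big)>0.
\end{equation}
\end{theorem}

The proof has three steps. A Cauchy--Schwarz argument that only duplicates the variables $\eps$, and never translates them, gives a square-integrable model $F$ for $f$. We cannot show that $F$ is non-negative. However, by using majorants with arbitrarily large $t$, we show that its projection $g$ to a suitable factor is non-negative. The constants $Bt$ do no harm at this point, since only a sign is at stake. Finally we apply the density Hales--Jewett theorem to $g$. The use of duality to construct models is due to Gowers \cite{Go} and to Reingold, Trevisan, Tulsiani and Vadhan \cite{RTTV}, and models bounded only in $L^2$ were used by Helfgott and de Roton \cite{HR}. Our replacement of one copy of $f$ at a time follows the densification method of Conlon, Fox and Zhao \cite{CFZ}. In the application, \eqref{1.3} comes from correlations of truncated divisor sums of the kind studied by Goldston and Y{\i}ld{\i}r{\i}m \cite{GY1,GY3}.

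The results have some limitations. We obtain lower bounds, not asymptotic formulas. We do not prove the conjecture for $\Q$, or in a field of small degree. Since the argument uses compactness, it gives no explicit value for $D(k)$, $z(k)$ or $[K_k:\Q]$.

\medskip
\emph{Notation.} We write $\E$ for an average and $\one$ for an indicator function. The degree of $K$ is $d$, and $\Nm$ is the norm of an element or an ideal. The letter $\fp$ denotes a non-zero prime ideal, $\mu$ is the M\"obius function on ideals, $\omega(\fd)$ is the number of prime ideals dividing $\fd$, and $\ord_\fd$ is multiplicative order modulo $\fd$. An element is totally positive if it is positive at every real place. A vector in $\Z^r$ is primitive if its coordinates have greatest common divisor $1$. The implied constants in Theorems \ref{T1}--\ref{T3} may depend on everything except $X$.

\section{Lemmas}

Our first lemma concerns the setting of Theorem \ref{T4}. It takes the place of the strong linear forms lemma of \cite{CFZ}.

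\begin{lemma}\label{L1}
Let $q\ge1$, put $t(q)=(2q+1)2^{2^{2q+1}}$, and let $\nu$ be $t(q)$-pseudorandom. Let $\Sigma,\Sigma'\subset\Gamma\setminus\{0\}$ have at most $q$ elements each, and let $w_\gamma,w'_\gamma$ be functions on $G$ bounded in absolute value by $1+\nu$. Then
\begin{equation}\label{2.1}
\lim_{N\to\infty}\E_{x,\eps,\eps'}\,(\nu(x)-1)\prod_{\gamma\in\Sigma}w_\gamma(x+\eps\gamma)\prod_{\gamma\in\Sigma'}w'_\gamma(x+\eps'\gamma)=0.
\end{equation}
\end{lemma}

The other lemmas are arithmetic, and are needed only in Section 7. Fix $K$ and a non-zero ideal $\fw$. Let $\fB\subset K\otimes\R$ be a half-open fundamental parallelepiped for the lattice $\fw$, translated so that its closure consists of invertible, totally positive elements. For a large integer $Q$ put $X=Q^d$. Then $\fw\cap Q\fB$ is a set of $X$ representatives for $\fw/Q\fw$, all of norm $\asymp X$. Let $\rho$ be the residue at $s=1$ of
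\[ \zeta_\fw(s)=\prod_{\fp\nmid\fw}(1-\Nm\fp^{-s})^{-1}. \]
Fix, once and for all, a smooth real function $\chi$ supported on $[-1,1]$ with $\chi(0)=1$, and let $c_\chi=\int_0^1\chi'(x)^2\,dx\ge1$. For $t\ge1$ define
\begin{equation}\label{2.2}
\nu_t(\alpha)=\frac{\rho\log R}{c_\chi}\bigg(\sum_{\fd\mid\alpha}\mu(\fd)\,\chi\Big(\frac{\log\Nm\fd}{\log R}\Big)\bigg)^2,\qquad R=X^{1/(4t)}.
\end{equation}
It will be important that the exponent $1/(4t)$ does not depend on $K$.

\begin{lemma}\label{L2}
There is a constant $C(t)\ge1$, depending only on $t$, with the following property. Let $l\le t$, let $b_1,\dots,b_l\in\OO$ be coprime to $\fw$, and put
\[ \mathcal C=\E_{\beta\in\fw\cap Q\fB}\prod_{i=1}^l\nu_t(\beta+b_i). \]
As $Q\to\infty$ we have, uniformly in the $b_i$,
\begin{equation}\label{2.3}
\mathcal C\ll(\log X)^{C(t)}.
\end{equation}
If the $b_i$ are distinct then, again uniformly,
\begin{equation}\label{2.4}
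|\mathcal C-1|\le e^{C(t)\sigma}-1+o(1),
\end{equation}
where
\[ \sigma=\sum_{\fp\nmid\fw}\frac1{\Nm\fp^2}+\sum_{i<j}\sigma(b_i-b_j),\qquad \sigma(b)=\sum_{\fp\mid b,\ \fp\nmid\fw}\frac1{\Nm\fp}. \]
\end{lemma}

This is a smoothed number field form of the correlation estimates of \cite{GY1,GY3}. We prove it by the Fourier method of \cite[Appendix D]{GT2}; compare also \cite{KMMSY}. The next lemma is all that we need to know about the distribution of primes.

\begin{lemma}\label{L3}
For fixed $b\in\OO$ coprime to $\fw$, as $Q\to\infty$,
\[ \#\{\beta\in\fw\cap Q\fB:\ \beta+b\in\cP\}\sim\frac{X}{\rho\log X}. \]
\end{lemma}

To control $\sigma$ on average we use a variant of a theorem of Romanoff \cite{Ro}.

\begin{lemma}\label{L4}
Let $\eta\in\OO$ be neither zero nor a root of unity. Let $C\ge1$ and $\delta>0$, and let $M_0$ be a positive integer. There is a positive multiple $M$ of $M_0$ such that
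\begin{equation}\label{2.5}
\sum_{\substack{\fd\ne\OO\\ (\fd,\,\eta(\eta^M-1))=1}}\frac{\mu^2(\fd)\,C^{\omega(\fd)}}{\Nm\fd\ \ord_\fd(\eta^M)}\le\delta.
\end{equation}
\end{lemma}

\section{Proof of the Lemmas}

\begin{proof}[Proof of Lemma \ref{L1}]
We remove the unknown functions by an induction in the spirit of Bergelson's \cite{Be}. A \emph{configuration} is a finite set $V\subset\Gamma^m$ together with functions $w_v$, $v\in V$, satisfying $|w_v|\le1+\nu$. Each point is labelled as a \emph{root}, in which case $w_v=\nu-1$, as a \emph{weight}, in which case $w_v=1+\nu$, or as \emph{free}. The value of the configuration is
\[ I=\E_{x,\beps}\prod_{v\in V}w_v(x+\beps\cdot v). \]
The average in \eqref{2.1} is the value of a configuration in $\Gamma^2$ with the root $(0,0)$ and the free points $(\gamma,0)$, $\gamma\in\Sigma$, and $(0,\gamma)$, $\gamma\in\Sigma'$.

Given a coordinate $j$ and an element $c\in\Gamma$, we define the \emph{step} $(j,c)$ as follows. Let $V_0=\{v\in V:v_j=c\}$. After replacing $x$ by $x-\eps_jc$, the factors with $v\in V_0$ do not involve $\eps_j$. Let $W$ be the product of their majorants $1+\nu$, and let $A$ be the product of the other factors. By the Cauchy--Schwarz inequality,
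\[ I^2\le\E W\cdot\E\big(W(\E_{\eps_j}A)^2\big). \]
If $|V|\le t(q)$, the first factor is bounded, by \eqref{1.3}. Expand the square using a new variable $\eps_j'$, and replace $x$ by $x+\eps_jc+\eps_j'c$. The second factor becomes the value $I'$ of a configuration in $\Gamma^{m+1}$, in which coordinate $j$ has been replaced by a pair of coordinates:
\begin{itemize}
\item a point of $V_0$ becomes one weight, with the pair $(c,c)$;
\item any other point $v$ becomes two points, with the pairs $(v_j,c)$ and $(c,v_j)$, which keep the label and the function of $v$.
\end{itemize}
The remaining coordinates are unchanged. The new points are therefore distinct, and $I^2\ll I'$.

We perform one \emph{round} for each of the distinct elements $c$ of $\Sigma\cup\Sigma'$ in turn. The round consists of the steps $(j,c)$, where $j$ runs through the coordinates present at the start of that round. A round doubles the number of coordinates, so there are fewer than $2^{2q+1}$ steps altogether. No configuration has more than $t(q)$ points.

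At the start of the round for $c$, each coordinate of a root is either $0$ or an element treated in an earlier round, and so differs from $c$. Hence roots are never turned into weights. A free point descended from $(\gamma,0)$ or $(0,\gamma)$ always has a coordinate equal to $\gamma$. In the round for $\gamma$, its free descendants keep that coordinate until the corresponding step, and then they become weights. Thus the final configuration has at least one root and no free points. On expanding the product and applying \eqref{1.3}, we see that its value tends to $0$. So does the value of the first configuration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Expanding the squares gives a sum over squarefree ideals $\fd_i,\fd_i'$, of norm at most $R$ and coprime to $\fw$. Their least common multiple $\fm$ has norm at most $X^{1/2}$. The conditions $\fd_i,\fd_i'\mid\beta+b_i$ are either inconsistent or place $\beta$ in one coset of $\fw\fm$ in $\fw$. By Minkowski's theorem, $\fw\fm$ has a non-zero element all of whose conjugates are $\ll(\Nm\fm)^{1/d}\le Q^{1/2}$. Multiplying it by an integral basis, we see that $\fw\fm$ has a fundamental domain of diameter $\ll Q^{1/2}$. The coset therefore contains a proportion $(1+O(Q^{-1/2}))/\Nm\fm$ of the $\beta$. These error terms contribute $Q^{-1/2}(\log X)^{O(1)}=o(1)$ to $\mathcal C$.

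Write $e^x\chi(x)=\int_\R\psi(\xi)e^{-ix\xi}\,d\xi$, where $\psi$ decays rapidly, and put $z_j=(1+i\xi_j)/\log R$ and $z_j'=(1+i\xi_j')/\log R$. The Chinese remainder theorem gives
\begin{equation}\label{3.1}
\mathcal C=\Big(\frac{\rho\log R}{c_\chi}\Big)^l\int_{\R^{2l}}\prod_{\fp\nmid\fw}F_\fp\ \prod_{j=1}^l\psi(\xi_j)\psi(\xi_j')\,d\xi_j\,d\xi_j'+o(1),
\end{equation}
where, with $p=\Nm\fp$,
\[ F_\fp=\E_{\beta\bmod\fp}\prod_{j=1}^l\big(1-\one_{\fp\mid\beta+b_j}\,p^{-z_j}\big)\big(1-\one_{\fp\mid\beta+b_j}\,p^{-z_j'}\big). \]
When $F_\fp$ is multiplied out, the terms other than $1$ have total absolute value at most $t4^tp^{-1-1/\log R}$. This justifies the interchanges, and bounds the Euler product by $\zeta_\fw(1+1/\log R)^{t4^t}$, which proves \eqref{2.3}.

For \eqref{2.4} we compare $F_\fp$ with
\[ F_\fp^*=\prod_{j=1}^l\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}}. \]
The ratio $F_\fp/F_\fp^*$ is always $1+O_t(p^{-1})$, and it is $1+O_t(p^{-2})$ if the $b_j$ are distinct modulo $\fp$. These constants depend only on $t$. The product of the ratios therefore differs from $1$ by at most $e^{C_1\sigma}-1$, where $C_1=C_1(t)$. Next, for fixed $\xi_j,\xi_j'$ and $Q\to\infty$,
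\[ (\rho\log R)^l\prod_{\fp\nmid\fw}F_\fp^*=\prod_{j=1}^l\frac{\rho\log R\ \zeta_\fw(1+z_j+z_j')}{\zeta_\fw(1+z_j)\zeta_\fw(1+z_j')}\longrightarrow\prod_{j=1}^l\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}. \]
The left side is bounded by a fixed polynomial in the $|\xi_j|,|\xi_j'|$. Indeed $\zeta_\fw(1+z_j+z_j')\ll\log R$, while $1/\zeta_\fw(1+z_j)\ll(1+|\xi_j|)^2/\log R$; the last bound follows from the pole when $|z_j|$ is small, and from the trivial bound $O(\log R)$ otherwise. We may thus apply dominated convergence, with or without absolute values. Since
\[ \iint\psi(\xi)\psi(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'=\int_0^\infty\chi'(x)^2\,dx=c_\chi, \]
we obtain $|\mathcal C-1|\le C_2(e^{C_1\sigma}-1)+o(1)$ with $C_2=C_2(t)\ge1$. This is at most $e^{C_1C_2\sigma}-1+o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
Normalize volume on $K\otimes\R$ so that $\OO$ has covolume $1$. Mitsui's prime number theorem \cite{Mi}, in the form given in \cite[\S1.2]{Kai}, states that for an open convex set $\mathcal K$ within distance $O(Q)$ of the origin,
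\[ \sum_{\substack{\pi\in\mathcal K\text{ prime}\\ \pi\equiv b\bmod\fw}}\log|\Nm\pi|=\frac{\operatorname{vol}\mathcal K}{|(\OO/\fw)^\times|\operatorname{Res}_{s=1}\zeta_K(s)}+o(Q^d). \]
Take $\mathcal K$ to be the interior of $b+Q\fB$; the boundary contains $O(Q^{d-1})$ points of $\OO$. The volume is $X\Nm\fw$, so the right side is $X/\rho+o(X)$. Every $\pi$ in the sum is totally positive and has $\log\Nm\pi=\log X+O(1)$. There are $O(X^{1/2})$ prime ideals of degree greater than one and norm $O(X)$, and each has $O(1)$ generators in $\mathcal K$. These may be discarded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L4}]
Implied constants here may depend on $K,\eta,C$ and $M_0$. Put $A=Cd$. A non-zero $a\in\OO$ with $\log|\Nm a|\ll Y$, where $Y\ge1$, has $O(Y)$ prime ideal factors. By Mertens' estimate,
\begin{equation}\label{3.2}
\prod_{\fp\mid a}\Big(1+\frac C{\Nm\fp}\Big)\ll(\log2Y)^A.
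\end{equation}
Let $\Phi(M)$ denote this product for $a=\eta^M-1$, so that $1\le\Phi(M)\ll(\log2M)^A$. Given a small $\kappa>0$, choose a multiple $M$ of $M_0$ which maximizes $\Phi(M)M^{-\kappa}$. Then $(M/M_0)^\kappa\le\Phi(M)$, and we have
\[ \log2M\ll\kappa^{-2},\qquad \Phi(jM)\le j^\kappa\Phi(M)\quad(j\ge1). \]

An ideal $\fd$ in \eqref{2.5} with $\ord_\fd(\eta^M)=j$ divides $\eta^{jM}-1$ and is coprime to $\eta^M-1$. These ideals contribute at most $(\Phi(jM)/\Phi(M)-1)/j\le(j^\kappa-1)/j$. With $Y_0=\exp(\kappa^{-1/3})$, the orders $j\le Y_0$ therefore contribute $\ll\kappa\log^2Y_0=\kappa^{1/3}$.

The ideals with $Y<\ord_\fd(\eta^M)\le2Y$ divide $a=\prod_{j\le2Y}(\eta^{jM}-1)$, and $\log|\Nm a|\ll MY^2$. By \eqref{3.2} they contribute $\ll(\log2MY)^A/Y$. Summing over $Y=Y_0,2Y_0,4Y_0,\dots$ gives $\ll\kappa^{-2A}/Y_0$. Both contributions tend to $0$ with $\kappa$.
\end{proof}

\section{A square-integrable model}

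Throughout Sections 4--6 we assume the hypotheses of Theorem \ref{T4}. We begin by choosing $r$. Let
\begin{equation}\label{4.1}
s=k(k-1),\qquad q_0=2^s-1,\qquad B_0=B\,t(q_0),\qquad \delta_0=\frac1{4B_0^2}.
\end{equation}
A \emph{combinatorial line} in $\{1,\dots,k\}^J$ consists of $k$ points which agree outside a non-empty set $I$ of coordinates, the $i$th point being equal to $i$ on $I$. By the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK}, there is $J=J(k,\delta_0)$ such that every subset of $\{1,\dots,k\}^J$ of density at least $\delta_0/2$ contains a combinatorial line. Choose $r\ge2$ so that
\begin{equation}\label{4.2}
(Bk)^k\sum_{p\text{ prime}}p^{-r}<c_0,\qquad\text{where}\quad c_0=\frac{\delta_0}{2^{k+1}(2k)^J}.
\end{equation}
Then $r$ depends only on $k$ and $B$.

Next we pass to a limit. Fix a non-principal ultrafilter on the positive integers, and write $\Lim$ for the limit along it. Consider the algebra of uniformly bounded sequences of real functions $a(x,\eps)$ on $G_N\times E_N$. By the theorems of Gelfand and Riesz, it is the algebra of continuous real functions on a compact space $\Omega$, which carries a probability measure with
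\[ \int a=\Lim_N\E_{x,\eps}\,a(x,\eps). \]
The formula $T^\gamma a(x,\eps)=a(x+\eps\gamma,\eps)$ defines a measure-preserving action of $\Gamma$ on $\Omega$. All $L^p$ norms and inner products below refer to $\Omega$, and $\sigma$-algebras are taken modulo null sets. We will use a standard fact: if $\cA$ is a unital algebra of bounded real functions, then each bounded function measurable for the $\sigma$-algebra generated by $\cA$ is the $L^2$ limit of a uniformly bounded sequence in $\cA$.

Let $\fX$ be the algebra of those $a$ which do not depend on $\eps$, that is, the uniformly bounded functions on $G$. Let $\cX$ be the $\sigma$-algebra it generates. This need not be invariant under $\Gamma$. Since $a-\E_\eps a$ is orthogonal to $\fX$, the conditional expectation $\E(a\mid\cX)$ is $\E_\eps a$.

For $q\ge1$ let $\cV_q$ be the linear span of the following functions on $G$:
\begin{equation}\label{4.3}
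D(x)=\E_\eps\prod_{\gamma\in\Sigma}w_\gamma(x+\eps\gamma),\qquad \Sigma\subset\Gamma\setminus\{0\},\quad|\Sigma|\le q,\quad w_\gamma\in\fX\cup\{f\}.
\end{equation}
The empty set gives $D=1$.

\begin{lemma}\label{L5}
For every $D\in\cV_q$ there is $[D]\in\fX$ with $\E_x(D-[D])^2\to0$. As an element of $L^2(\cX)$ it is unique and depends linearly on $D$. For the function \eqref{4.3}, $\|[D]\|_\infty$ is bounded in terms of $B$, $q$ and the suprema of those $w_\gamma$ which are taken from $\fX$. Moreover the linear functional $\ell(D)=\Lim_N\E_xf(x)D(x)$ satisfies
\begin{equation}\label{4.4}
|\ell(D)|\le B\,t(q)\,\|[D]\|_2\qquad(D\in\cV_q).
\end{equation}
\end{lemma}

\begin{proof}
Take a $t(q)$-pseudorandom $\nu$ with $f\le Bt(q)\nu$. For the function \eqref{4.3} we have $|D|\le c\bar D$, where $c$ is bounded in the manner stated and $\bar D(x)=\E_\eps\prod\nu(x+\eps\gamma)$, the product being over those $\gamma$ with $w_\gamma=f$. By \eqref{1.3} with $m=1$ and $m=2$ we have $\E(\bar D-1)^2\to0$. We may therefore take $[D]$ to be $D$ truncated at $\pm c$. The first assertions follow. For any $D\in\cV_q$, Lemma \ref{L1} gives $\E(\nu-1)D^2\to0$, and hence
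\[ (\E fD)^2\le(Bt(q))^2\,\E\nu\ \E\nu D^2=(Bt(q))^2\,\E D^2+o(1). \]
This proves \eqref{4.4}.
\end{proof}

Let $\cH$ be the closure of $\{[D]:D\in\cV_{q_0}\}$ in $L^2(\cX)$. By \eqref{4.4} there is $F\in\cH$ such that
\begin{equation}\label{4.5}
\ell(D)=\langle F,[D]\rangle\quad(D\in\cV_{q_0}),\qquad \|F\|_2\le B_0,\qquad \int F=1.
\end{equation}
The majorants with larger $t$ are used only through the following observation. For any \emph{fixed} $q$,
\begin{equation}\label{4.6}
\text{if $D_n\in\cV_q$ and $[D_n]\to H\in\cH$ in $L^2$, then $\ell(D_n)\to\langle F,H\rangle$.}
\end{equation}
To see this, take $D_n'\in\cV_{q_0}$ with $[D_n']\to H$, and apply \eqref{4.4} in $\cV_{\max(q,q_0)}$ to $D_n-D_n'$.

\section{A non-negative model}

Choose $y^{(1)},\dots,y^{(J)}$ uniformly from $\{1,\dots,n\}^r$, and choose $I$ uniformly from the non-empty subsets of $\{1,\dots,J\}$, all independently. Let $\lambda_n$ be the distribution of $y^I=\sum_{a\in I}y^{(a)}$. It has two properties that we will use repeatedly:
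\begin{enumerate}
\item[(i)] for each $z\in\Z^r$ we have $\sum_y|\lambda_n(y+z)-\lambda_n(y)|\to0$;
\item[(ii)] each fibre of a non-zero homomorphism $\Z^r\to\Gamma$ has measure at most $1/n$.
\end{enumerate}
Both hold for the uniform measure on $\{1,\dots,n\}^r$, and are preserved by convolution and mixture.

For functions $a_i\in L^\infty$ define
\begin{equation}\label{5.1}
\Delta_j(a_i:i\ne j)=\Lim_n\sum_y\lambda_n(y)\prod_{i\ne j}T^{\varphi_i(y)-\varphi_j(y)}a_i,
\end{equation}
the limit being taken in the weak topology of $L^2$. This operation is multilinear, takes non-negative functions to a non-negative function, and is bounded by $\prod\|a_i\|_\infty$. It is continuous for the $L^2$ norm on uniformly bounded sets. Since norm-closed convex sets are weakly closed, \eqref{5.1} is also a limit \emph{in norm} of the same averages with $\lambda_n$ replaced by a finite convex combination of the $\lambda_m$, $m\ge n$. These combinations still satisfy (i) and (ii).

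Let $\cY$ be the $\sigma$-algebra generated by all the functions \eqref{5.1}. A \emph{monomial of length at most $q$} is a product
\begin{equation}\label{5.2}
\prod_{\gamma\in\Sigma}T^\gamma b_\gamma,\qquad \Sigma\subset\Gamma\setminus\{0\},\quad|\Sigma|\le q,\quad b_\gamma\in\fX.
\end{equation}
Let $\fP_q$ be the linear span of these. If $\Phi\in\fP_q$, then $\E_\eps\Phi\in\cV_q$ and $[\E_\eps\Phi]=\E(\Phi\mid\cX)$.

\begin{lemma}\label{L6}
If $\Psi\in L^2(\cY)$ then $\E(\Psi\mid\cX)\in\cH$.
\end{lemma}

\begin{proof}
Let $u\in L^2(\cX)$ be orthogonal to $\cH$. We must show that $u$ is orthogonal to $L^2(\cY)$. We use seminorms related to those of Host and Kra \cite{HK}, and a change of variables as in Zhao \cite{Zh}.

List the $s$ non-zero homomorphisms $\varphi_i-\varphi_j$, $i\ne j$, as $\psi_1,\dots,\psi_s$. Let $0\le e\le s$, and let $\tau=(\tau_1,\dots,\tau_e)$ be finitely supported probability measures on $\Z^r$. For $v\in L^1$ put
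\[ \|v\|_\tau=\sup\bigg|\E_{z_1\sim\tau_1,\dots,z_e\sim\tau_e}\int T^{\psi_1(z_1)+\dots+\psi_e(z_e)}v\ \prod_{l=1}^eW_l(z_1,\dots,z_e)\bigg|, \]
where the supremum is over functions $W_l$, with values in the unit ball of $L^\infty$, such that $W_l$ does not depend on $z_l$. For $e=0$ this is $|\int v|$. The seminorm $\|v\|_\tau$ is at most $\|v\|_1$ and is invariant under $\Gamma$. Consequently it does not increase when the $\tau_l$ are convolved with other finitely supported probability measures. Call $v$ \emph{$e$-negligible} if $\inf_\tau\|v\|_\tau=0$. This property is preserved by $L^1$ limits. By convolving, one can find a single $\tau$ making finitely many $e$-negligible functions as small as desired.

We claim that $u\Phi$ is $e$-negligible whenever $\Phi$ is a monomial of length at most $2^{s-e}-1$. For $e=0$ this holds because $\E(\Phi\mid\cX)\in\cH$. Suppose that it holds for some $e<s$. Let $\Phi$ be a monomial \eqref{5.2} of length at most $2^{s-e-1}-1$, and put $v=u\Phi$. If $-\gamma\notin\Sigma\cup\{0\}$ and $b\in\fX$, then $\Phi\,T^\gamma(b\Phi)$ is a monomial of length at most $2^{s-e}-1$. Hence $v\,T^\gamma(b\Phi)$ is $e$-negligible. Letting $b\to u$ in $L^2$, we find that $v\,T^\gamma v$ is $e$-negligible. Now the Cauchy--Schwarz inequality, applied so as to remove $W_{e+1}$, gives
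\[ \|v\|_{(\tau_1,\dots,\tau_{e+1})}^2\le\E_{z,z'\sim\tau_{e+1}}\big\|v\,T^{\psi_{e+1}(z-z')}v\big\|_{(\tau_1,\dots,\tau_e)}. \]
Take $\tau_{e+1}$ to be uniform on $\{1,\dots,n\}^r$. The pairs with $-\psi_{e+1}(z-z')\in\Sigma\cup\{0\}$ contribute at most $2^s\|v\|_2^2/n$. The other terms can be made arbitrarily small by the choice of $\tau_1,\dots,\tau_e$. Since $n$ is arbitrary, the claim follows. In particular $u$ is $s$-negligible.

Now let $\Psi$ be a finite product of functions \eqref{5.1}, all of whose arguments are bounded by $1$. Fix $\tau=(\tau_1,\dots,\tau_s)$ and put $\gamma(\mathbf z)=\psi_1(z_1)+\dots+\psi_s(z_s)$. Then
\[ \int u\Psi=\E_{\mathbf z\sim\tau}\int T^{\gamma(\mathbf z)}u\ T^{\gamma(\mathbf z)}\Psi. \]
Approximate each factor of $\Psi$ in norm by an average over its own variable $y$, as explained after \eqref{5.1}. By (i) we may replace each such $y$ by $y-z_1-\dots-z_s$, with an error tending to $0$. For fixed values of the variables $y$, the function $T^{\gamma(\mathbf z)}\Psi$ is then replaced by a product of functions of the form
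\[ T^{\gamma(\mathbf z)+\psi_l(y-z_1-\dots-z_s)}a,\qquad|a|\le1. \]
Such a function does not depend on $z_l$. Grouping them according to $l$ gives $|\int u\Psi|\le\|u\|_\tau$, and so $\int u\Psi=0$. The products $\Psi$, including the empty product, span a dense subspace of $L^2(\cY)$.
\end{proof}

Let $\cA$ be the set of $\cY$-measurable functions which are $L^2$ limits of a sequence that is bounded in $L^\infty$ and lies in a single space $\fP_q$. Here $q$ may depend on the function. Since $\fP_q\fP_{q'}\subseteq\fP_{q+q'}$, the set $\cA$ is a unital algebra. Let $\cZ\subseteq\cY$ be the $\sigma$-algebra it generates, and put
\[ g=\E(F\mid\cZ). \]

\begin{lemma}\label{L7}
We have $g\ge0$, $\int g=1$ and $\|g\|_2\le B_0$. Further, if each $a_i$ lies in $\fX$ or in $L^\infty(\cZ)$, then $\Delta_j(a_i:i\ne j)$ is $\cZ$-measurable.
\end{lemma}

\begin{proof}
The mean and the norm bound come from \eqref{4.5}. Let $\Phi\in\cA$, and let $\Phi_n\in\fP_q$ be a bounded sequence converging to it. The function $D_n=\E_\eps\Phi_n^2$ lies in $\cV_{2q}$. It is non-negative on $G$, so $\ell(D_n)\ge0$. Also $[D_n]\to\E(\Phi^2\mid\cX)$, which lies in $\cH$ by Lemma \ref{L6}. By \eqref{4.6},
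\[ \langle g,\Phi^2\rangle=\langle F,\Phi^2\rangle=\langle F,\E(\Phi^2\mid\cX)\rangle=\lim_n\ell(D_n)\ge0. \]
Letting $\Phi$ tend boundedly to the indicator of $\{g<0\}$, we obtain $g\ge0$.

For the last assertion, suppose first that each $a_i$ lies in $\fX$ or $\fP_q$, and that $\|a_i\|_\infty\le c$. The product in \eqref{5.1} then belongs to $\fP_{kq}$, unless some $\varphi_i(y)-\varphi_j(y)$ lies in a certain finite set. By (ii) we may omit these $y$. Thus $\Delta_j$ is an $L^2$ limit of elements of $\fP_{kq}$ bounded by $c^{k-1}$. By continuity, $\Delta_j\in\cA$ whenever each $a_i$ lies in $\fX$ or $\cA$. A second use of continuity allows arguments in $L^\infty(\cZ)$.
\end{proof}

\section{Proof of Theorem \ref{T4}}

For $a_1,\dots,a_k\in L^\infty$ let
\[ \cS(a_1,\dots,a_k)=\Lim_n\sum_y\lambda_n(y)\int\prod_{i=1}^kT^{\varphi_i(y)}a_i. \]
For each $j$ this equals $\langle a_j,\Delta_j(a_i:i\ne j)\rangle$. For $w_1,\dots,w_k\in\fX\cup\{f\}$ let
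\begin{equation}\label{6.1}
\cS^*(w_1,\dots,w_k)=\Lim_n\sideset{}{'}\sum_y\lambda_n(y)\,\Lim_N\E_{x,\eps}\prod_{i=1}^kw_i\big(x+\eps\varphi_i(y)\big),
\end{equation}
where the dash restricts the sum to those $y$ for which the $\varphi_i(y)$ are distinct. By \eqref{1.3} the inner limits are bounded uniformly in $y$. By (ii), $\cS^*=\cS$ when all the $w_i$ lie in $\fX$.

Put $g_A=\min(g,A)$ for $A=1,2,\dots$. We claim that for $0\le j\le k$ and all non-negative $b_1,\dots,b_j\in\fX$,
\begin{equation}\label{6.2}
\cS^*(b_1,\dots,b_j,f,\dots,f)=\sup_A\cS(b_1,\dots,b_j,g_A,\dots,g_A).
\end{equation}
This is true for $j=k$. Assume it for some $j\ge1$, and fix $b_1,\dots,b_{j-1}$. Let $w_i=b_i$ for $i<j$ and $w_i=f$ for $i>j$. For $y$ as in \eqref{6.1} put
\[ D_y(x)=\E_\eps\prod_{i\ne j}w_i\big(x+\eps(\varphi_i(y)-\varphi_j(y))\big). \]
Since $k-1\le q_0$ we have $D_y\in\cV_{q_0}$, and by Lemma \ref{L5} the functions $[D_y]$ are uniformly bounded. Let $H\in\cH$ be the weak limit of $\sum'_y\lambda_n(y)[D_y]$ along the ultrafilter. Translating $x$ and using \eqref{4.5}, we obtain
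\begin{align}
\cS^*(b_1,\dots,b_{j-1},b,f,\dots,f)&=\langle b,H\rangle\qquad(b\in\fX),\label{6.3}\\
\cS^*(b_1,\dots,b_{j-1},f,f,\dots,f)&=\langle F,H\rangle.\label{6.4}
\end{align}

Let $\Psi_A=\Delta_j(b_1,\dots,b_{j-1},g_A,\dots,g_A)$. By Lemma \ref{L7} these functions are non-negative, increase with $A$, and are $\cZ$-measurable. By \eqref{6.2} and \eqref{6.3},
\[ \langle b,H\rangle=\sup_A\langle b,\E(\Psi_A\mid\cX)\rangle \]
for every non-negative $b\in\fX$. Taking $b=1$ shows that the increasing sequence $\E(\Psi_A\mid\cX)$ has an integrable limit, and general $b$ shows that the limit is $H$. As $H\in L^2$, the convergence takes place in $L^2$. Since $F$ is $\cX$-measurable and $\Psi_A$ is $\cZ$-measurable,
\[ \langle F,H\rangle=\lim_A\langle F,\Psi_A\rangle=\lim_A\langle g,\Psi_A\rangle=\sup_A\langle g_A,\Psi_A\rangle, \]
the last step by monotone convergence. Together with \eqref{6.4}, this is \eqref{6.2} for $j-1$. The claim follows.

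Let $\Omega_0=\{g\ge1/2\}$. By Lemma \ref{L7} and the Cauchy--Schwarz inequality, $\Omega_0$ has measure at least $\delta_0$. The case $j=0$ of \eqref{6.2} gives
\begin{equation}\label{6.5}
\cS^*(f,\dots,f)\ge2^{-k}\Lim_n\sum_y\lambda_n(y)m(y),\qquad m(y)=\int\prod_{i=1}^kT^{\varphi_i(y)}\one_{\Omega_0}.
\end{equation}
Fix $y^{(1)},\dots,y^{(J)}$. To a word $(i_1,\dots,i_J)\in\{1,\dots,k\}^J$ attach the event with indicator
\[ T^{\varphi_{i_1}(y^{(1)})+\dots+\varphi_{i_J}(y^{(J)})}\one_{\Omega_0}. \]
Each event has probability at least $\delta_0$. Hence, with probability at least $\delta_0/2$, a proportion at least $\delta_0/2$ of them occur, and then all the events along some combinatorial line occur. For a given line with variable set $I$ this has probability $m(y^I)$, and there are at most $k^J$ lines for each $I$. Thus $k^J\sum_Im(y^I)\ge\delta_0/2$. Averaging over the $y^{(a)}$ gives $\sum_y\lambda_n(y)m(y)\ge\delta_0/(2(2k)^J)$, and so
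\begin{equation}\label{6.6}
\cS^*(f,\dots,f)\ge c_0.
\end{equation}

It remains to discard the vectors that are not primitive. The $\lambda_n$-probability that a prime $p$ divides every coordinate is at most $(1/p+1/n)^r$, and it is zero if $p>Jn$. By dominated convergence, the non-primitive vectors have measure at most $\sum_pp^{-r}+o(1)$. When all $w_i=f$, each inner limit in \eqref{6.1} is at most $(Bk)^k$, by \eqref{1.3} with $t=k$. It follows from \eqref{4.2} and \eqref{6.6} that the inner limit is positive for some primitive $y$ occurring in \eqref{6.1}. Its coordinates are positive, and Theorem \ref{T4} is proved. \qed

\section{Application to primes}

We first prove Theorem \ref{T3}. Put $B=4c_\chi$ and $r=r(k,B)$. Suppose that the theorem fails for $k$. Then for every $N\ge2$ there are a number field $K$, an $N$-rich set $U$ with its element $\theta$, and distinct $h_1,\dots,h_k\in\OO$, all depending on $N$, such that
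\begin{equation}\label{7.1}
\liminf_{X\to\infty}\frac{\Pi(X)(\log X)^k}X=0.
\end{equation}
Choose multiplicatively independent $\eta_1,\dots,\eta_N\in U$. Call a prime ideal \emph{special} if it divides $\eta_1\cdots\eta_N$ or has norm at most $N$. Multiplying all the $h_i$ by one element of $U$ does not increase $\Pi(X)$. By (c) we may therefore assume that every special prime divides every $h_i$.

Define $\iota=\iota_N:(\Z^r)^k\to\OO$ by
\[ \iota(y^{(1)},\dots,y^{(k)})=\sum_{i=1}^kP_{y^{(i)}}(\theta)\,h_i. \]
By a diagonal argument, restrict $N$ to a subsequence along which each element of $(\Z^r)^k$ is either eventually inside or eventually outside the kernel of $\iota_N$. Let $\Gamma$ be the quotient by the subgroup of elements that are eventually inside. It is finitely generated and torsion-free. The subgroup is also finitely generated, so after discarding finitely many $N$ we may regard $\iota$ as a homomorphism $\Gamma\to\OO$. Each fixed non-zero $\gamma\in\Gamma$ has $\iota\gamma\ne0$ for all large $N$. Let $\varphi_i:\Z^r\to\Gamma$ be induced by the inclusion of the $i$th factor. Then
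\begin{equation}\label{7.2}
\iota\varphi_i(y)=P_y(\theta)h_i,
\end{equation}
and the choice $y=(1,0,\dots,0)$ shows that the $\varphi_i$ are distinct. Identify $\Gamma$ with $\Z^{d_0}$, and write $|\gamma|$ for the maximum norm.

We now construct $G_N$, $E_N$ and $f$. Until $Q$ has been chosen, $N$ is fixed, implied constants may depend on all the data attached to $N$, and $o(1)$ refers to $Q\to\infty$.

\medskip
\emph{The modulus.} Put $\delta=1/(10N^2)$ and $C=\exp(N^3)$. Take a finite set of prime ideals which includes all divisors of the non-zero elements $\iota\gamma$ with $|\gamma|\le2N$, and outside which $\sum\Nm\fp^{-2}\le\delta$. Choose $M_0$ so that each of these primes divides $\eta_1(\eta_1^{M_0}-1)$. Let $M$ be given by Lemma \ref{L4} with $\eta=\eta_1$, and let $\fw$ be the product of the distinct prime ideals dividing $\eta_1\cdots\eta_N(\eta_1^M-1)$. Every prime in our finite set divides $\fw$. Let $\fB$, $\rho$, $X=Q^d$ and $\nu_t$ be as in Section 2.

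Put $L=\lfloor N^{1/d_0}\rfloor$ and $\Gamma_L=\{0,\dots,L-1\}^{d_0}$. There is $a\in\OO$ such that $a+\iota\gamma$ is coprime to $\fw$ for all $\gamma\in\Gamma_L$. Indeed, modulo a special prime we may take $a\equiv1$, while any other prime has more than $N\ge|\Gamma_L|$ residue classes.

\medskip
\emph{The system.} Let $M'=|(\OO/\fw)^\times|$ and $Y=\lfloor(\log X)^{1/2}\rfloor$, and put
\[ E=\big\{\eta_1^{Mn_1}(\eta_2^{n_2}\cdots\eta_N^{n_N})^{M'}:\ 1\le n_1,\dots,n_N\le Y\big\}\subset U. \]
This set has $Y^N$ elements, and their conjugates are at most $e^{O(Y)}=Q^{o(1)}$ in absolute value. For $\eps\in E$ and $\gamma\in\Gamma$ we have $(\eps-1)\iota\gamma\in\fw$, since a prime factor of $\fw$ divides $\iota\gamma$ if it is special, and divides $\eps-1$ otherwise. Hence each $\eps\in E$ defines a homomorphism
\[ \Gamma\longrightarrow G=\fw/Q\fw\times\Gamma/L\Gamma,\qquad\gamma\longmapsto\big((\eps-1)\iota\gamma,\ \gamma\big). \]
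Each $x\in G$ has a unique representative $(\beta,\gamma)$ with $\beta\in\fw\cap Q\fB$ and $\gamma\in\Gamma_L$. Define
\[ \alpha(x)=\beta+a+\iota\gamma,\qquad f(x)=\rho\log X\cdot\one_{\cP}(\alpha(x)). \]
If $Q$ is large and $\alpha(x)\in\cP$, then $\Nm\alpha(x)>X^{1/4}$, so the sum in \eqref{2.2} equals $1$. With Lemma \ref{L3}, this shows that for large $Q$
\begin{equation}\label{7.3}
f(x)\le Bt\,\nu_t(\alpha(x))\quad(t\ge1),\qquad|\E f-1|\le1/N.
\end{equation}

\medskip
\emph{Pseudorandomness.} Suppose that $t,m\le N$ and $2C(t)<N$. Let $V\subset\Gamma^m$ have at most $t$ elements, all with coordinates of norm at most $N$, and suppose that $\iota$, applied coordinatewise, is injective on $V$. We claim that, for large $Q$ and each fixed $\gamma\in\Gamma_L$, writing $x=(\beta,\gamma)$,
\begin{equation}\label{7.4}
\bigg|\E_{\beta}\,\E_{\beps\in E^m}\prod_{v\in V}\nu_t\big(\alpha(x+\beps\cdot v)\big)-1\bigg|\le\frac1N.
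\end{equation}

Let $\gamma_v\in\Gamma_L$ be congruent to $\gamma+v_1+\dots+v_m$ modulo $L$, and put
\[ b_v=a+\iota\gamma_v+\sum_{j=1}^m(\eps_j-1)\iota v_j. \]
These elements are coprime to $\fw$. For all but a proportion $O(Q^{-1/2})$ of the $\beta$, no reduction modulo $Q\fw$ is needed, and $\alpha(x+\beps\cdot v)=\beta+b_v$ for every $v$. By the divisor bound, all the values of $\nu_t$ involved are at most $X^{o(1)}$. Up to an error $o(1)$, the average over $\beta$ is therefore the quantity $\mathcal C$ of Lemma \ref{L2}.

Let $v\ne v'$ and $b=b_v-b_{v'}$. For some $j$ the coefficient $\iota(v_j-v_j')$ of $\eps_j$ in $b$ is non-zero, and all its prime factors divide $\fw$. Thus $b=0$ for a proportion at most $Y^{-N}$ of the $\beps$. By \eqref{2.3}, these $\beps$ contribute $O((\log X)^{C(t)-N/2})=o(1)$. Also, on varying only the exponent $n_1$ in $\eps_j$, we see that for $\fd$ coprime to $\fw$
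\begin{equation}\label{7.5}
\E_{\beps}\one_{\fd\mid b}\le\frac1{\ord_\fd(\eta_1^M)}+\frac1Y.
\end{equation}
A non-zero $b$ has $O(Y)$ prime factors, so those of norm greater than $\log X$ contribute $o(1)$ to $\sigma(b)$. For the others we use $\exp(N^3/\Nm\fp)\le1+C/\Nm\fp$ and multiply out. By \eqref{7.5} and Lemma \ref{L4},
\begin{align*}
\E_{\beps}\one_{b\ne0}\,e^{N^3\sigma(b)}&\le(1+o(1))\bigg(1+\delta+\frac1Y\prod_{\Nm\fp\le\log X}\Big(1+\frac C{\Nm\fp}\Big)\bigg)\\
&=1+\delta+o(1).
\end{align*}
There are at most $N^2$ pairs $v,v'$, and $C(t)\le N$. By \eqref{2.4} and the inequality of the arithmetic and geometric means, the left side of \eqref{7.4} is at most $e^{N\delta}(1+\delta)-1+o(1)$. This proves \eqref{7.4}.

\medskip
\emph{The choice of $Q$.} Suppose that $r\le N$, that $y\in\{1,\dots,N\}^r$ is primitive, and that $\gamma\in\Gamma_L$ satisfies
\begin{equation}\label{7.6}
\gamma+\varphi_i(y)\in\Gamma_L\qquad(1\le i\le k).
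\end{equation}
By \eqref{7.2}, for all but a proportion $O(Q^{-1/2})$ of the $\beta$ we have
\[ \alpha\big(x+\eps\varphi_i(y)\big)=\alpha(x)+uh_i\quad(1\le i\le k),\qquad u=\eps P_y(\theta). \]
Here $u\in U$, by (b). All values of $\alpha(\cdot)$ have norm at most $C_3X$, where $C_3$ does not depend on $Q$. Hence
\begin{equation}\label{7.7}
\E_\beta\,\E_\eps\prod_{i=1}^kf\big(x+\eps\varphi_i(y)\big)\le(\rho\log X)^k\Big(\frac{\Pi(C_3X)}X+O(Q^{-1/2})\Big).
\end{equation}
Since $\Pi$ is non-decreasing, \eqref{7.1} shows that the right side is at most $1/N$ for arbitrarily large $Q$. We fix such a $Q$, large enough for \eqref{7.3} and for the finitely many instances of \eqref{7.4} and \eqref{7.7}.

\medskip
Now let $N\to\infty$ along our subsequence. Any fixed $t$, $m$ and $V$ with $|V|\le t$ eventually satisfy the conditions of \eqref{7.4}. So $x\mapsto\nu_t(\alpha(x))$ is $t$-pseudorandom for every $t$. In view of \eqref{7.3}, Theorem \ref{T4} applies, and gives a fixed vector $y$ satisfying \eqref{1.4}. On the other hand, \eqref{7.6} fails for only a proportion $O_y(1/L)$ of the $\gamma\in\Gamma_L$, with a constant independent of $N$. For these $\gamma$ the left side of \eqref{7.7} is at most $2(Bk)^k$, by \eqref{7.3} and \eqref{7.4}. For the others it is at most $1/N$. Since $L\to\infty$, the average in \eqref{1.4} tends to $0$. This contradiction proves Theorem \ref{T3}. \qed

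\begin{proof}[Proof of Theorem \ref{T2}]
Let $D=D(k)$, and let $z$ be the larger of $D^2$ and the $D$th prime. The set of positive integers with no prime factor greater than $z$ is $D$-rich in $\Z$, with $\theta=1$. Apply Theorem \ref{T3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A theorem of Skolem \cite{Sk} (see also \cite{CR}) states that a polynomial in $\Z[x]$ whose coefficients have greatest common divisor $1$ takes a unit value at some algebraic integer. Let $D=D(k)$. We apply this theorem to the product of $x$, the polynomials $x^j-1$ with $1\le j\le4^{D+1}$, and all the polynomials $P_y(x)$ occurring in (b). The hypothesis holds by Gauss's lemma. We obtain an algebraic integer $\theta$ at which each factor is a unit, and we put $K_k=\Q(\theta)$.

Let $K\supseteq K_k$ and $U=\OO^\times$. Then (b) holds. Modulo any prime ideal, $\theta$ is invertible and has order greater than $4^{D+1}$. Every prime ideal therefore has norm greater than $4^{D+1}$, and (c) holds vacuously. A prime ideal above $2$ has norm at most $2^d$, so $d>2D+2$. By Dirichlet's theorem the unit rank is at least $d/2-1>D$, which gives (a).

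Thus $U$ is $D$-rich. For each large $X$, Theorem \ref{T3} gives a unit $u$ and $\gg X(\log X)^{-k}$ elements $\alpha'\in\OO$ for which every $\alpha'+uh_i$ has prime norm at most $X$. Put $\alpha=u^{-1}\alpha'$. Then $\alpha\in\OO$, and $\alpha+h_i=u^{-1}(\alpha'+uh_i)$ generates the same prime ideal as $\alpha'+uh_i$. This completes the proof.
\end{proof}

\end{document}
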